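\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\px}{\partial_x}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Growth of Sobolev norms for generalized KdV]{On the growth of Sobolev norms for solutions of generalized Korteweg--de Vries equations on the line}
\author{Claude}
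\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of KdV type equations keep the regularity of their data on right half-lines, with bounds that depend on the length of the time interval. We show that this dependence cannot be removed, and that weak turbulence occurs for local, autonomous equations of this type on the real line.

For an explicit smooth nonlinearity we find an open set of rapidly decaying data whose solutions are bounded in $H^1$, while their $H^k$ norms are asymptotic to a positive multiple of $(\log t)^{k/3-1/2}$ for every $k\geq2$. Other nonlinearities give growth in any prescribed $H^s$, $s>1$, or faster than any prescribed subpolynomial rate. For a generic flat perturbation of the modified KdV equation, generic smooth solutions are unbounded in every $H^s$, $s>1$.

The growth is produced by a breather whose crest grazes the level at which the equation stops being integrable.
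\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the regularity, over long times, of real solutions to the initial value problem (IVP) for the \emph{generalized Korteweg--de Vries equation}
\begin{equation}\label{gkdv}
\left\{
\begin{array}{ll}
\partial_tu+\px^3u+\px f(u)=0, & x,t\in\R,\\
u(x,0)=u_0(x), &
\end{array}
\right.
\end{equation}
where $f$ is a smooth function.

On bounded time intervals the subject is well understood. Using the smoothing effect of Kato \cite{Kato}, Isaza, Linares and Ponce proved that one-sided regularity propagates.

\begin{thm}[\cite{ILP1}]\label{ilp}
Let $f(u)=u^{p}$ with an integer $p\geq2$. Let $u$ solve \eqref{gkdv} on $[0,T]$, with $u_0\in H^{s}(\R)$ for some $s>3/4$. If $u_0\in H^k((x_0,\infty))$, then for all $v,\delta>0$
\begin{equation}\label{prop}
\sup_{0\leq t\leq T}\int_{x_0+\delta-vt}^\infty(\px^ku)^2(x,t)\dd x\leq c,
\end{equation}
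where $c$ depends on $k,v,\delta$, on the two norms of $u_0$, and on $T$.
\end{thm}

This principle was extended to fractional regularity in \cite{KLPV} and to the Benjamin--Ono equation in \cite{ILP2}. Mendez \cite{Mendez} established it for the whole family $\partial_tu-D_x^{\alpha+1}\px u+u\px u=0$, $0<\alpha<1$, which joins Benjamin--Ono to KdV. See \cite{GR} for recent work. These proofs use weighted energy estimates, and their constants grow with $T$.

The question left open is whether such growth really takes place. In its global form it reads: \emph{if the conservation laws keep a smooth solution bounded in $H^1$, can its higher Sobolev norms be unbounded?} This is the problem of weak turbulence, raised for Hamiltonian equations by Bourgain \cite{B96,B00}.

For KdV and modified KdV the answer is no, because there is a conservation law at each integer order. For other powers there are polynomial upper bounds, due to Staffilani \cite{St}. On the line one also has a reason to expect boundedness: a sum of solitons and a smooth free wave is bounded in every $H^s$.

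The examples of growth that we know are of a different nature. For the cubic Schr\"odinger equation on $\mathbb T^2$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained arbitrarily large finite growth. Unbounded orbits were found after modifying the linear part \cite{B96} or the nonlinearity \cite{Hani} on the Fourier side, and on the product spaces $\R\times\mathbb T^d$ \cite{HPTV}. They also exist for nonlocal integrable models, namely the Szeg\H{o} equation \cite{Poc,GG} and the Calogero--Moser equation \cite{GL}. For the critical equation $f(u)=u^5$ there are global solutions which concentrate as $t\to\infty$ \cite{MMR}, but these are unbounded already in $H^1$. To our knowledge, no equation \eqref{gkdv} with smooth $f$ was known to have a smooth solution that is bounded in $H^1(\R)$ and unbounded in a higher Sobolev space.

Our main result provides an explicit equation for which this happens, for an open set of data and at an exact rate. We take the data in the Fr\'echet space
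\[
\cZ=\{u\in\mathcal S(\R):\ e^{x/4}u\in H^\infty(\R)\}.
\]

\begin{thmx}\label{A}
Let $f(u)=2u^3$ for $u\leq1$, and $f(u)=2u^3+e^{-1/(u-1)}$ for $u>1$. There is a non-empty open set $\cO\subset\cZ$ with the following property. For $u_0\in\cO$ the solution of \eqref{gkdv} is global and bounded in $H^1(\R)$, and for every integer $k\geq2$ the limit
\begin{equation}\label{rate}
\lim_{t\to\infty}\frac{\|u(t)\|_{H^k}}{(\log t)^{\frac k3-\frac12}}
\end{equation}
exists and belongs to $(0,\infty)$. Moreover, $\|u(t)\|_{H^s}\to\infty$ for every real $s>3/2$, and
\begin{equation}\label{half}
\sup_{t\geq0}\int_0^\infty(\px^6u)^2(x,t)\dd x=\infty.
\end{equation}
\end{thmx}

By \eqref{half}, an estimate of the form \eqref{prop} cannot hold uniformly in $T$ for this equation, even for Schwartz data.

Theorem \ref{A} is a case of a general law. From now on we write
\[
f(u)=2u^3+g(u).
\]
We call $g\in C^\infty(\R)$ \emph{admissible} if it is bounded, vanishes on $(-\infty,1]$, and satisfies $g(1+h)=e^{-\Phi(h)}$ on some interval $0<h\leq h_*$. Here $\Phi$ is required to be convex and decreasing, with
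\begin{equation}\label{adm}
\lim_{h\to0}h|\Phi'(h)|=\infty,\qquad
|\Phi^{(j+1)}(h)|\leq C_j\frac{|\Phi'(h)|}{h^j}\quad(j\geq1),\qquad
\int_0^{h_*}|\Phi'|^{1/3}<\infty.
\end{equation}
For instance, $\Phi(h)=h^{-p}+\mathrm{const}$ is allowed when $0<p<2$.

\begin{thmx}\label{B}
Let $g$ be admissible. There is a non-empty open set $\cO\subset\cZ$ such that, for $u_0\in\cO$, the solution of \eqref{gkdv} is global, is bounded in $H^1(\R)$, and satisfies $|u|\leq2$ for $t\geq0$. Furthermore, there is a positive function $h(t)\to0$ with
\begin{equation}\label{hlaw}
\Phi(h(t))\sim\tfrac12\log t\qquad\text{as }t\to\infty,
\end{equation}
for which the following holds. If $k\in\mathbb N$ and $\int_0^{h_*}|\Phi'|^{k/3}=\infty$, then for some $c_k=c_k(u_0)>0$
\begin{equation}\label{law}
\|\px^ku(t)\|_{L^2}^2\sim c_k\int_{h(t)}^{h_*}|\Phi'(y)|^{k/3}\dd y\qquad\text{as }t\to\infty.
\end{equation}
\end{thmx}

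The integral diverges for all $k\geq3$, whatever $g$ is. By choosing $g$ we can reach every exponent above the energy space, or every rate below a power of $t$.

\begin{cor}\label{cor}
In each of the following cases there is an admissible $g\in C_0^\infty(\R)$, as close to $0$ as we wish in $\mathcal S(\R)$, for which the stated property holds for all data in a non-empty open subset of $\cZ$.
\begin{itemize}
\item[(i)] Given $s>1$, one has $\|u(t)\|_{H^s}\to\infty$ as $t\to\infty$.
\item[(ii)] Given a continuous function $\phi\geq1$ with $\log\phi(t)=o(\log t)$, one has $\|u(t)\|_{H^6}\geq\phi(t)$ for all large $t$.
\end{itemize}
\end{cor}

Finally, unbounded orbits are typical in the sense of Baire. Let $\mathcal X$ be the closed subspace of $\mathcal S(\R)$ formed by the functions that vanish to infinite order at $0$.

\begin{thmx}\label{C}
There is a residual set of $g\in\mathcal X$ with the following property. For a residual set of data $u_0\in H^\infty(\R)$, the solution of \eqref{gkdv} satisfies $\sup_{t\geq0}\|u(t)\|_{H^s}=\infty$ for every $s>1$.
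\end{thmx}

Let us describe the mechanism. Below the level $u=1$ the equation is the modified KdV (mKdV) equation, which has breathers \cite{Wad}. Take a breather that moves to the right and whose crest reaches the height $1+h$ once in each period. It feels $g$ only near the crest, in a region of size $\ell=|\Phi'(h)|^{-1/2}$ in both $x$ and $t$. A pulse of duration $\ell$ emits waves at frequencies of order $\ell^{-1/3}$, and these escape to the left.

The height of a breather is proportional to its mass, so each pulse lowers the crest. The next pulse is then shorter, and it radiates at a higher frequency. Since $g$ is flat at the level $1$, the process never ends. A loss of height $\mathrm dh$ adds a multiple of $\ell^{-2k/3}\mathrm dh$ to the square of the $H^k$ norm, and this is \eqref{law}.

The difficulty is to follow infinitely many pulses, whose size $e^{-\Phi(h)}$ becomes negligible compared with the radiation already emitted. Here we use that the dispersion is one-sided. We describe the solution by scattering data taken from the right, on a line in the upper half-plane. On that line the flow is dissipative, and it forgets the old radiation.

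Several tools come from earlier work. The equations for the scattering data of a perturbed equation are due to Kaup \cite{Kaup} and to Karpman and Maslov \cite{KM}. They have long been used formally to compute the damping of breathers \cite{KiM}, and rigorously by Deift and Zhou \cite{DZ} for the defocusing Schr\"odinger equation. Our trace formula is of the type introduced by Deift and Trubowitz \cite{DT}. Moving the spectral parameter off the real line corresponds to the exponential weights of Kato \cite{Kato} and of Pego and Weinstein \cite{PW}. The sign of the loss in one pulse is a Fermi golden rule, as in Soffer and Weinstein \cite{SW}. Baire arguments for the growth of norms appear in \cite{Hani,GG}. The new ingredient is the grazing mechanism, which drives the radiated frequency to infinity.

\begin{rem}
\begin{itemize}
\item[(I)] The solutions in Theorem \ref{A} have no decomposition into finitely many solitons or breathers, a free wave with $H^2$ data, and a remainder bounded in $H^2$.
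\item[(II)] The mKdV breathers are orbitally stable in $H^2$ \cite{AM}, and they are observed numerically to be robust under perturbations of the equation \cite{HRSY}. The proof of Corollary \ref{cor} shows that a breather can become unbounded in $H^2$ under a perturbation of $f$ that is arbitrarily small in $C^\infty$.
\item[(III)] We use that $f$ is not analytic and that the unperturbed equation has exact breathers. Our results do not decide the question for pure powers, for the nonlocal equations of \cite{Mendez}, or on the circle.
\end{itemize}
\end{rem}

Section 2 fixes the notation, and Section 3 collects facts about the IVP, the function $g$ and the breathers. The scattering data and their evolution are studied in Section 4. Theorem \ref{B} is proved in Section 5, and the other statements are deduced from it in Section 6.

\section{Notation}

Potentials and solutions are real valued, and $H^\infty(\R)=\bigcap_sH^s(\R)$. We write $A\lesssim B$ if $A\leq CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. The symbol $A\sim B$ means that $A/B\to1$. Constants may depend on $g$ and on the orders $j,k$ of differentiation.

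For $v,w\in\mathbb C^2$ we set $v\cdot w=v_1w_1+v_2w_2$, without complex conjugation. The spectral parameter is denoted by $z$, and $\langle z\rangle=(1+|z|^2)^{1/2}$. We use two lines, oriented from left to right, and a small disc:
\[
\Gamma_1=\{\im z=\tfrac1{32}\},\qquad \Gamma_2=\{\im z=\tfrac1{16}\},\qquad
\cD=\{|\zeta-\zeta_*|\leq10^{-3}\},
\]
where $\zeta_*=\frac18+\frac i4$. Points of $\cD$ are written $\zeta=\xi+i\eta$.

For an admissible $g$ we put
\[
\ve(h)=e^{-\Phi(h)},\qquad \ell(h)=|\Phi'(h)|^{-1/2}.
\]

\section{Preliminary}

We begin with the classical theory of the IVP.

\begin{thm}[\cite{Kato}]\label{wp}
Let $g$ be smooth and bounded, with $g(0)=0$, and let $G(s)=\int_0^sg$. For $u_0\in H^\infty$ the IVP \eqref{gkdv} has a unique global solution in $C(\R:H^\infty)$. The quantities
\[
\int u^2\dd x\qquad\text{and}\qquad\int\big((\px u)^2-u^4-2G(u)\big)\dd x
\]
are conserved, and they bound $\|u(t)\|_{H^1}$ uniformly in time. On a bounded time interval, each norm $\|u(t)\|_{H^j}$ is bounded in terms of $\|u_0\|_{H^j}$. If $u_0\in\cZ$, then $u\in C^1([0,\infty):\cZ)$.
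\end{thm}

An $L^2$ estimate for the difference of two solutions, followed by interpolation, shows that $u(t)\in H^\infty$ depends continuously on $(g,u_0)\in\mathcal X\times H^\infty$.

The next lemma is the propagation of regularity in an exponentially weighted moving frame. In this form it \emph{is} uniform in time.

\begin{lem}\label{kato}
Let $u\in C^1([0,T]:\cZ)$ solve \eqref{gkdv}, let $|\dot X(t)|\leq1$, and set $w=e^{(x-X(t))/10}u$. If $\|u(t)\|_{L^\infty}+\|w(t)\|_{L^2}\leq K$ on $[0,T]$, then
\[
\|w(t)\|_{H^j}\leq C(j,K,f)\qquad\text{for }1\leq t\leq T.
\]
\end{lem}

\begin{proof}
With $\kappa=1/10$,
\[
\partial_tw+(\px-\kappa)^3w+\kappa\dot Xw=-(\px-\kappa)\big(e^{\kappa(x-X)}f(u)\big).
\]
Moser's inequality on unit intervals gives $\|e^{\kappa(x-X)}f(u)\|_{H^j}\lesssim\|w\|_{H^j}$. The term $-3\kappa\px^2w$ is dissipative, so
\[
\frac{\mathrm d}{\mathrm dt}\|w\|_{H^j}^2+\kappa\|w\|_{H^{j+1}}^2\lesssim\|w\|_{H^j}^2 .
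\]
Interpolating with the $L^2$ bound, we see that $y=\|w\|_{H^j}^2$ obeys $y'\leq C-cy^{1+1/j}$. This bounds $y(t)$ for $t\geq1$, independently of $y(0)$.
\end{proof}

\begin{lem}\label{flat}
Let $g$ be admissible and $h$ small, and write $\ve=\ve(h)$, $\ell=\ell(h)$.
\begin{itemize}
\item[(a)] The function $\ell$ is non-decreasing, $|\ell'|\lesssim\ell/h$, and $h^3\lesssim\ell^2=o(h)$. Also $\ve\lesssim_Mh^M$ for every $M$. In particular $\ell^{-M}\lesssim\ve^{-\delta}$ for all $M,\delta>0$.
\item[(b)] For $y\geq-\ell^2$ and $j\geq0$ one has $|g^{(j)}(1+h-y)|\lesssim\ve\,\ell^{-2j}e^{-y/(2\ell^2)}$.
\item[(c)] As $h\to0$, $\ve^{-1}g(1+h-\ell^2y)\to e^{-y}$ locally uniformly in $y$.
\end{itemize}
\end{lem}

\begin{proof}
The first condition in \eqref{adm} gives $\ell^2=o(h)$ and
\begin{equation}\label{f1}
\ve(h')/\ve(h)\lesssim_M(h'/h)^M\qquad(0<h'\leq h).
\end{equation}
By convexity $\ell$ is non-decreasing. Hence $h|\Phi'(h)|^{1/3}\leq\int_0^h|\Phi'|^{1/3}\lesssim1$. The second condition gives $|\ell'|\lesssim\ell/h$. This proves (a), and also (c), because $\ell$ is asymptotically constant on intervals of length $o(h)$.

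The second condition also gives $|g^{(j)}(1+h')|\lesssim\ve(h')\ell(h')^{-2j}$, and $\ell(h)/\ell(h')\leq(h/h')^C$ for $h'\leq h$. By convexity, $\ve(h-y)\leq\ve e^{-y/\ell^2}$ for $y$ of either sign. This proves (b) for $y\leq0$. For $0<y<h$, write $\ve(h-y)$ as a product of two square roots, and use \eqref{f1} on one of them to absorb the power of $h/(h-y)$. For $y\geq h$ the left side of (b) vanishes.
\end{proof}

\subsection{Breathers}
For $\zeta=\xi+i\eta\in\cD$ and $X,\theta\in\R$, set
\[
B(x;\zeta,X,\theta)=2\px\arctan\Big(\frac\eta\xi\,\frac{\sin\Theta}{\cosh Y}\Big),\qquad
\Theta=2\xi(x-X)-\theta,\quad Y=2\eta(x-X).
\]
This function solves the mKdV equation $\partial_tu+\px^3u+\px(2u^3)=0$ when $\zeta$ is constant and
\begin{equation}\label{Vw}
\dot X=V(\zeta):=4\eta^2-12\xi^2,\qquad\dot\theta=\omega(\zeta):=16\xi|\zeta|^2;
\end{equation}
see \cite{Wad,AM}. On $\cD$ we have $\frac1{20}<V<\frac1{12}$ and $\frac1{10}<\omega<\frac15$. Note also that $8i\zeta^3=-2i\zeta V-i\omega$.

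With $\nu=\eta/\xi$, a direct computation gives
\[
1-\frac B{4\eta}=\frac{(\nu\sin\Theta+\frac12\sinh Y)^2+(1-\cos\Theta)\cosh Y+\frac14(\cosh Y-1)(3\cosh Y-1)}{\cosh^2Y+\nu^2\sin^2\Theta}.
\]
Since $B$ changes sign under $\theta\mapsto\theta+\pi$, it follows that $|B|\leq4\eta$. It also follows that, uniformly for $\zeta\in\cD$,
\begin{equation}\label{crest}
4\eta-B(x;\zeta,X,\theta)\gtrsim\min\big\{1,\ |x-X|^2+\dist(\theta,2\pi\mathbb Z)^2\big\}.
\end{equation}
Thus the height $4\eta$ is reached once in each period, at a maximum which is non-degenerate in $(x,t)$.

\section{The Integrable Problem}

For $u\in\mathcal S(\R)$ consider the Zakharov--Shabat system
\begin{equation}\label{zs}
\px v=\begin{pmatrix}-iz&u\\-u&iz\end{pmatrix}v.
\end{equation}
For $\im z\geq0$, let $\varphi$ and $\psi$ be the Jost solutions, normalized by $e^{izx}\varphi\to(1,0)$ as $x\to-\infty$ and $e^{-izx}\psi\to(0,1)$ as $x\to+\infty$. Define
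\[
a=\det(\varphi,\psi),\qquad m=\varphi/a,\qquad n=e^{-izx}\psi,\qquad\Psi=\psi\cdot\psi.
\]
The function $\widetilde\psi(x,z)=(\psi_2(x,-z),-\psi_1(x,-z))$ also solves \eqref{zs}. For real $z$ we have $\varphi=a\widetilde\psi+b\psi$ for some $b(z)$, so that
\begin{equation}\label{scat}
m=\widetilde\psi+R\psi,\qquad R=b/a.
\end{equation}
At a simple zero $\zeta$ of $a$, the norming constant $\gamma\neq0$ is defined by $\varphi(\cdot,\zeta)=\gamma a'(\zeta)\psi(\cdot,\zeta)$. Thus $m$ has residue $\gamma\psi(\cdot,\zeta)$ there.

We use the following classical facts; see \cite{AKNS,FT,Wad}.

\begin{itemize}
\item[(S1)] The function $a$ is analytic in the upper half-plane and continuous up to $\R$, where $|a|^2+|b|^2=1$. One has $a(-\bar z)=\overline{a(z)}$ and $\psi(x,-\bar z)=\overline{\psi(x,z)}$. Simple zeros and their norming constants depend smoothly on $u\in L^1$.

\item[(S2)] As $z\to\infty$ in the closed upper half-plane, there are asymptotic expansions
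\[
\log a(z)\simeq-i\sum_{k\geq0}\frac{E_k(u)}{(2z)^{2k+1}},\qquad
(m\cdot\psi)(x,z)\simeq-i\sum_{k\geq0}\frac{E_k'(u)(x)}{(2z)^{2k+1}}.
\]
Here $E_k$ are the conserved quantities of mKdV, and $E_k'$ is the $L^2$ gradient. In particular $E_0=\int u^2$ and $E_1=\int((\px u)^2-u^4)$. In general, $E_k$ equals $\|\px^ku\|_{L^2}^2$ plus integrals of monomials with $2j\geq4$ factors and $2k+2-2j$ derivatives.

\item[(S3)] Under the mKdV flow $a$ is constant, $\partial_tb=8iz^3b$ and $\partial_t\gamma=8i\zeta^3\gamma$. Replacing $u$ by $u(\cdot-X)$ multiplies $b$ by $e^{-2izX}$ and $\gamma$ by $e^{-2i\zeta X}$.

\item[(S4)] For $u=B(\cdot;\zeta,X,\theta)$ one has $b=0$, $\|u\|_{L^2}^2=8\eta$ and
\[
a(z)=a_\zeta(z):=\frac{(z-\zeta)(z+\bar\zeta)}{(z-\bar\zeta)(z+\zeta)}.
\]
\end{itemize}

By (S3), (S4) and \eqref{Vw}, the norming constant of $B(\cdot;\zeta,X,\theta)$ at $\zeta$ is
\begin{equation}\label{gam}
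\gamma=\gamma_0(\zeta)e^{-2i\zeta X-i\theta},
\end{equation}
where $\gamma_0$ is smooth and does not vanish. Expanding $\log a_\zeta$, we find that $E_k(B)=e_k(\zeta)$, where
\[
e_k(\zeta)=\frac{4}{2k+1}\im(2\zeta)^{2k+1};\qquad e_0=8\eta,\quad e_1=\tfrac{32}3(3\xi^2\eta-\eta^3).
\]

We need two variational formulas. Differentiate $\det(\delta\varphi,\psi)$ and $\det(\delta\varphi,\varphi)$ in $x$ and integrate over $\R$. This gives
\begin{equation}\label{var}
\delta a=\int\delta u\,\varphi\cdot\psi\dd x,\qquad \delta R=-\int\delta u\,m\cdot m\dd x.
\end{equation}
Also, by \eqref{zs}, every solution $v$ satisfies
\begin{equation}\label{sq}
\px(v\cdot v)=2iz(v_2^2-v_1^2).
\end{equation}

\begin{lem}\label{jost}
Let $u\in\cZ$.
\begin{itemize}
\item[(a)] For $\im z\geq\frac1{32}$ and $x\in\R$, both $|n|$ and $|e^{izx}\varphi|$ are bounded in terms of $\|u\|_{L^2}$.
\item[(b)] Suppose that $|\px^ju|\lesssim e^{-x/10}$ on $[-2,\infty)$ for each $j$. Then, for $|\im z|\leq\frac1{32}$ and $x\geq-2$,
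\[
|\px^jn|\lesssim1,\qquad n=(0,1)+O(\langle z\rangle^{-1}).
\]
If two such potentials satisfy $|\px^j(u-u^*)|\lesssim\delta e^{-x/10}$ there for each $j$, then $|\px^j(n-n^*)|\lesssim\delta$.
\item[(c)] The function $\psi$ is analytic for $\im z>-\frac18$, and \eqref{scat} holds for $0\leq\im z\leq\frac1{16}$ wherever $a\neq0$. In this strip $b$ decays rapidly, and $\langle z\rangle^2b\in L^\infty$ depends continuously on $u\in\cZ$.
\end{itemize}
\end{lem}

\begin{proof}
The function $n$ solves
\begin{equation}\label{volt}
n_1(x)=-\int_0^\infty e^{2izy}(un_2)(x+y)\dd y,\qquad n_2(x)=1+\int_x^\infty un_1\dd y.
\end{equation}
Eliminating $n_1$, we get a Volterra equation for $n_2$. If $\im z\geq\frac1{32}$, its kernel is bounded by
\[
|u(y)|\int_{-\infty}^y|u(y')|e^{-(y-y')/16}\dd y',
\]
whose integral in $y$ is at most $16\|u\|_{L^2}^2$. Gronwall's inequality bounds $n_2$, and then the Cauchy--Schwarz inequality bounds $n_1$. The same argument applies to $\varphi$. This is (a).

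In (b) we have $|e^{2izy}|\leq e^{y/16}$, which is dominated by the decay of $u$. So Gronwall's inequality applies to \eqref{volt} and to the difference of two such systems. The $x$-derivatives fall on $un_2$ and $un_1$, and they are estimated by induction. One integration by parts in $y$ gives the factor $\langle z\rangle^{-1}$.

The analyticity in (c) follows in the same way from the decay $e^{-x/4}$. For $\im z\geq0$, the function $e^{izx}\varphi_1$ and its $x$-derivatives are bounded uniformly in $z$, and they depend continuously on $u\in\mathcal S$. The claims about $b$ follow by integrating by parts in
\[
b=-\int e^{-2izx}u\,(e^{izx}\varphi_1)\dd x.\qedhere
\]
\end{proof}

We say that $u\in\cZ$ is \emph{of breather type}, with eigenvalue $\zeta$, if
\[
\zeta\in\cD,\qquad a(\zeta)=0,\qquad \|u\|_{L^2}^2\leq8\eta+\tfrac1{32}.
\]

\begin{lem}\label{zeros}
Let $u$ be of breather type. Then $|a|\geq\frac12|a_\zeta|$ for $\im z\geq\frac1{32}$. Hence $\zeta$ and $-\bar\zeta$ are the only zeros of $a$ in that region, and they are simple. Moreover,
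\begin{equation}\label{mb}
|e^{izx}m(x,z)|\lesssim1\qquad\text{for }x\in\R,\ z\in\Gamma_1\cup\Gamma_2\cup\mathcal C,
\end{equation}
where $\mathcal C$ is the circle $|z-\zeta_*|=2\cdot10^{-3}$.
\end{lem}

\begin{proof}
Put $q=a/a_\zeta$ and $\mu=\|u\|_{L^2}^2-8\eta$. By (S1) and the maximum principle, $|q|\leq1$. By (S2), $q=1-\frac{i\mu}{2z}+O(z^{-2})$. Therefore $H=i\frac{1-q}{1+q}$ satisfies $\im H\geq0$ and $zH\to-\mu/4$.

By the Herglotz representation, $H$ is the Cauchy transform of a positive measure of mass $\mu/4$. So $|1-q|\leq2|H|\leq\mu/(2\im z)\leq1/2$ for $\im z\geq\frac1{32}$. Now \eqref{mb} follows from Lemma \ref{jost}(a).
\end{proof}

For $u$ of breather type we define $X\in\R$ and $\theta\in\R/2\pi\mathbb Z$ by \eqref{gam}. We then set
\[
B=B(\cdot;\zeta,X,\theta),\qquad\rho(z)=e^{2izX}R(z),\qquad\cE_k=E_k(u)-e_k(\zeta).
\]
Thus $B$ is the breather with the same discrete data as $u$, and $\rho$ is the reflection coefficient seen from its center. The quantity $\cE_k$ is the part of $E_k$ carried by the radiation. Let $(\zeta_1,\gamma_1)=(\zeta,\gamma)$ and $(\zeta_2,\gamma_2)=(-\bar\zeta,-\bar\gamma)$.

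\begin{lem}[Trace formula]\label{trace}
If $u$ is of breather type and $\Gamma$ is $\Gamma_1$ or $\Gamma_2$, then
\begin{equation}\label{tr}
E_k'(u)(x)=-\frac2\pi\int_\Gamma(2z)^{2k}R(z)\Psi(x,z)\dd z+4i\sum_{j=1,2}(2\zeta_j)^{2k}\gamma_j\Psi(x,\zeta_j).
\end{equation}
\end{lem}

\begin{proof}
Let $r$ be large. Let $\Gamma^r$ be the path from $-r$ to $r$ made of the part of $\Gamma$ inside $|z|=r$ and of two short arcs of that circle. Integrate $(2z)^{2k}m\cdot\psi$ along $\Gamma^r$, and back along the upper semicircle. By Lemma \ref{zeros}, the result is $2\pi i\sum_j(2\zeta_j)^{2k}\gamma_j\Psi(x,\zeta_j)$.

By (S2), the integral over the semicircle tends to $\frac\pi2E_k'(u)(x)$, because the other odd powers of $z$ integrate to zero. On $\Gamma^r$ we have $m\cdot\psi=\widetilde\psi\cdot\psi+R\Psi$. The function $\widetilde\psi\cdot\psi$ is odd in $z$ and analytic for $|\im z|<\frac18$, so it contributes nothing. Since $R$ decays rapidly, we may let $r\to\infty$.
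\end{proof}

For $k=0$ the left side of \eqref{tr} is $2u$. This allows us to recover $u$ on a right half-line.

\begin{lem}\label{recon}
Let $u$ be of breather type and $L>0$. Then
\[
|u(x)-B(x)|\lesssim_L\|\rho\|_{L^1(\Gamma_2)}\,e^{-(x-X)/8}\qquad\text{for }x\geq X-L.
\]
\end{lem}

\begin{proof}
By translation we may take $X=0$, so that $|\gamma_j|\approx1$. Put $\delta=\|\rho\|_{L^1(\Gamma_2)}$ and $D(x)=\int_x^\infty|u-B|$. Let $n_B$ be the function $n$ of the potential $B$. Subtract the equations \eqref{volt} for $u$ and for $B$, and use Lemma \ref{jost}(a) and $\|B\|_{L^1}\lesssim1$. Gronwall's inequality gives $|n-n_B|(x,\zeta_j)\lesssim D(x)$.

Now subtract the formulas \eqref{tr} with $k=0$ for $u$ and for $B$. Since $\Psi=e^{2izx}n\cdot n$, we get
\[
-D'(x)=|u-B|(x)\lesssim\delta e^{-x/8}+e^{-2\eta x}D(x).
\]
Integrating from $+\infty$ yields $D(x)\lesssim_L\delta e^{-x/8}$ for $x\geq-L$, and the lemma follows.
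\end{proof}

\subsection{The Perturbed Problem}
We regard \eqref{gkdv} as the mKdV equation with the force
\[
F=-\px g(u).
\]

\begin{prop}\label{evol}
Let $u\in C^1(I:\cZ)$ solve \eqref{gkdv} on an interval $I$. Suppose that $u(t)$ is of breather type, and that $F(t)$ is supported in $|x-X(t)|\leq1$. Then
\begin{gather}
|\dot\zeta|+|\dot X-V(\zeta)|+|\dot\theta-\omega(\zeta)|\lesssim\|F\|_{L^1_x},\label{par}\\
\partial_tR=8iz^3R-\int F\,m\cdot m\dd x\qquad(z\in\Gamma_1\cup\Gamma_2),\label{Req}\\
\frac{\mathrm d\cE_k}{\mathrm dt}=-\frac2\pi\int_{\Gamma_1}(2z)^{2k}R\,A\dd z,\qquad\text{where }A(z,t)=\int F\,\Psi\dd x.\label{Eeq}
\end{gather}
\end{prop}

\begin{proof}
By the chain rule, the time derivative of each quantity is its derivative along the mKdV flow, given by (S3), plus its variation in the direction $F$. So \eqref{Req} follows from \eqref{var}.

The first formula in \eqref{var} gives $\dot\zeta_j=-\gamma_j\int F\,\Psi(\cdot,\zeta_j)\dd x$. Since $e_k=\frac{2}{(2k+1)i}\sum_j(2\zeta_j)^{2k+1}$, we obtain
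\[
\frac{\mathrm d}{\mathrm dt}e_k(\zeta)=4i\sum_j(2\zeta_j)^{2k}\gamma_j\int F\,\Psi(\cdot,\zeta_j)\dd x.
\]
On the other hand, $\frac{\mathrm d}{\mathrm dt}E_k(u)=\int F\,E_k'(u)\dd x$. Subtracting and using \eqref{tr} proves \eqref{Eeq}.

To prove \eqref{par} at a given time, translate so that $X=0$ at that time. The formula for $\dot\zeta$ shows that $|\dot\zeta|\lesssim\|F\|_{L^1}$. For compactly supported potentials, $R$ is meromorphic in the plane and has residue $\gamma$ at $\zeta$. So \eqref{var} gives
\[
\delta\gamma=-\frac1{2\pi i}\oint_{\mathcal C}\int\delta u\,m\cdot m\dd x\dd z.
\]
For compactly supported $\delta u$, both sides are continuous in $u\in L^1$. Hence the formula holds for our potential as well.

By \eqref{mb} it follows that $\dot\gamma/\gamma=8i\zeta^3+O(\|F\|_{L^1})$. Comparing with \eqref{gam}, we find
\[
2\zeta(\dot X-V)+(\dot\theta-\omega)=O(\|F\|_{L^1}).
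\]
The imaginary and real parts of this relation complete the proof of \eqref{par}.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{main}

For a function of breather type we put
\[
h=4\eta-1.
\]
This is the amount by which the crest of $B$ exceeds the level $1$. Along a solution we write $\ve(t)=\ve(h(t))$ and $\ell(t)=\ell(h(t))$.

Let $h_0>0$ be small, depending on $g$, and let $B^0=B(\cdot;\zeta_*+ih_0/4,0,-\pi)$. We take for $\cO$ an open neighborhood of $B^0$ in $\cZ$, all of whose elements are of breather type and satisfy
\begin{equation}\label{data}
\begin{gathered}
\|u_0-B^0\|_{H^1}<h_0/10,\qquad|\zeta(0)-\zeta_*|<h_0,\qquad|\theta(0)+\pi|<1,\\
\tfrac12h_0<h(0)<\tfrac32h_0,\qquad
\sup_{\Gamma_1\cup\Gamma_2}\langle z\rangle^2|\rho(z,0)|<\ve(0)^2 .
\end{gathered}
\end{equation}
Such a neighborhood exists by (S1), (S4) and Lemma \ref{jost}(c). In this section no constant depends on $h_0$, on $u_0\in\cO$, or on time. By Theorem \ref{wp}, $\|u(t)\|_{H^1}\lesssim1$ and $\|u(t)\|_{L^2}^2\leq2+3h_0$.

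We argue by continuity. Suppose that on $[0,T]$ the function $u(t)$ is of breather type and
\begin{equation}\label{boot}
0<h(t)\leq2h_0,\qquad\|\rho(t)\|_{L^1(\Gamma_2)}\leq\ve(t)^{7/8}.
\end{equation}
We choose $\theta(t)$ continuous and real valued. In Steps 1--4 we work on $[0,T]$, and in Step 5 we show that $T$ is arbitrary. Lemma \ref{flat}(a) is used without comment to absorb powers of $\ell^{-1}$ in small powers of $\ve^{-1}$.

\medskip\noindent\textit{Step 1. Location of the force.}
Fix a large constant $L$. By Lemma \ref{recon} and \eqref{boot},
\begin{equation}\label{close}
|u-B|\lesssim\ve^{7/8}e^{-(x-X)/8}\qquad\text{for }x\geq X-L.
\end{equation}
Since $\|B\|_{L^2}^2=2+2h$, it follows that
\[
\int_{-\infty}^{X-L}u^2\dd x\leq3h_0+\int_{-\infty}^{X-L}B^2\dd x+O(\ve^{7/8}).
\]
We choose first $L$ large and then $h_0$ small. The $H^1$ bound then gives $|u|\leq1/2$ for $x\leq X-L$. In particular $|u|\leq2$ everywhere.

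By \eqref{crest} and \eqref{close}, $g(u)$ is supported in the set where
\begin{equation}\label{supp}
|x-X|^2+\dist(\theta,2\pi\mathbb Z)^2\lesssim h.
\end{equation}
Moreover $u\leq1+h+\ell^2$. Lemma \ref{flat}(b) gives $|g^{(j)}(u)|\lesssim\ve\ell^{-2j}$, and so $\|F\|_{L^1}\lesssim\ve^{15/16}$. Proposition \ref{evol} now applies:
\begin{equation}\label{par2}
|\dot\zeta|+|\dot X-V(\zeta)|+|\dot\theta-\omega(\zeta)|\lesssim\ve^{15/16}.
\end{equation}
Consequently $\frac1{32}\leq\dot X\leq\frac1{10}$ and $\frac1{20}\leq\dot\theta\leq\frac14$. Also $h$, $\ve$ and $\ell$ vary slowly:
\begin{equation}\label{slow}
\Big|\frac{\dot h}h\Big|+\Big|\frac{\dot\ve}\ve\Big|+\Big|\frac{\dot\ell}\ell\Big|\leq\ve^{1/2}.
\end{equation}

Define $t_N$, for $N=0,1,\dots$, by $\theta(t_N)=2\pi N$. Then $t_0>8$ and $25<t_{N+1}-t_N\lesssim1$. We call $I_N=[t_N-1,t_N+1]$ the $N$-th \emph{window}. By \eqref{supp}, $g(u)$ vanishes outside the windows and near their endpoints. So $\zeta$ and all the $\cE_k$ are constant between windows.

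For $t\in I_N$ and $|x-X|\leq1$, estimates \eqref{crest} and \eqref{close} give
\[
1+h-u\geq c(|x-X|^2+|t-t_N|^2)-\ell^2.
\]
By Lemma \ref{flat}(b) and \eqref{slow},
\begin{equation}\label{mass}
\int_{I_N}\|g(u(t))\|_{L^1_x}\dd t\lesssim\ve(t_N)\ell(t_N)^2.
\end{equation}

\medskip\noindent\textit{Step 2. Damping of the reflection coefficient.}
By \eqref{Req},
\[
\partial_t\rho=(8iz^3+2iz\dot X)\rho-e^{2izX}\int F\,m\cdot m\dd x.
\]
For $z=\lambda+i\sigma\in\Gamma_1\cup\Gamma_2$ we have $4\sigma^2\leq\frac1{64}$. Hence, for an absolute constant $c_0>0$,
\[
\re(8iz^3+2iz\dot X)=-24\sigma\lambda^2-2\sigma(\dot X-4\sigma^2)\leq-c_0\langle z\rangle^2.
\]
This is the point where we use that the breather moves to the right.

By \eqref{mb}, the source term is $O(\|F\|_{L^1})$. After an integration by parts using \eqref{sq}, it is also $O(\langle z\rangle\|g(u)\|_{L^1})$. Therefore
\begin{equation}\label{duh}
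\begin{split}
|\rho(z,t)|\lesssim{}&e^{-c_0\langle z\rangle^2t}\langle z\rangle^{-2}\ve(0)^2\\
&+\int_0^te^{-c_0\langle z\rangle^2(t-s)}\min\big\{\ve(s)^{15/16},\langle z\rangle\|g(u(s))\|_{L^1}\big\}\dd s.
\end{split}
\end{equation}
Using the first entry of the minimum and \eqref{slow}, we get
\begin{equation}\label{rho1}
|\rho(z,t)|\lesssim\ve(t)^{15/16}\langle z\rangle^{-2}\qquad(z\in\Gamma_1\cup\Gamma_2).
\end{equation}
This improves the second bound in \eqref{boot}.

At the beginning of a window more is true, since the force has been off for a time longer than $2$. Use the second entry of the minimum, and sum over the earlier windows by means of \eqref{mass} and \eqref{slow}. This gives
\begin{equation}\label{old}
|\rho(z,t_N-1)|\lesssim\ve(t_N)\ell(t_N)^2\,\langle z\rangle e^{-c_0\langle z\rangle^2}.
\end{equation}

\medskip\noindent\textit{Step 3. Approximation by an exact breather.}
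By \eqref{close} and the $L^\infty$ bound, $\|e^{(x-X)/10}u\|_{L^2}\lesssim1$. Lemma \ref{kato} then gives $|\px^ju|\lesssim e^{-(x-X)/10}$ for $t\geq1$. We interpolate this with \eqref{close} on unit intervals, and obtain
\begin{equation}\label{close2}
|\px^j(u-B)|\lesssim\ve^{3/4}e^{-(x-X)/10}\qquad(t\geq1,\ x\geq X-L).
\end{equation}

Fix a window contained in $[0,T]$. In this step and the next we translate time and space so that $t_N=0$ and $X(t_N)=0$. We freeze $\zeta$, $h$, $\ve$ and $\ell$ at their values at $t_N$. Let
\[
B^*(x,t)=B(x;\zeta,V(\zeta)t,\omega(\zeta)t),\qquad F^*=-\px g(B^*),\qquad|t|\leq1.
\]
We mark with a star the objects associated with $B^*$. By \eqref{par2} and \eqref{close2},
\[
|\px^j(u-B^*)|\lesssim\ve^{3/4}e^{-x/10}\qquad\text{for }x\geq-2.
\]
Both $F$ and $F^*$ are supported in $|x|\leq2$. By the chain rule and Lemma \ref{flat}(b),
\[
|\px^jF|+|\px^jF^*|\lesssim\ve^{15/16},\qquad|\px^j(F-F^*)|\lesssim\ve^{5/3}.
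\]
Recall that $A=\int e^{2izx}F\,n\cdot n\dd x$, and let $A^*=\int F^*\Psi^*\dd x$. Integration by parts and Lemma \ref{jost}(b) show that, for $|\im z|\leq\frac1{32}$ and every $j$,
\begin{equation}\label{Aest}
|A|+|A^*|\lesssim\ve^{15/16}\langle z\rangle^{-j},\qquad|A-A^*|\lesssim\ve^{5/3}\langle z\rangle^{-j}.
\end{equation}
Likewise, \eqref{sq} and \eqref{mass} give
\begin{equation}\label{Aint}
\int_{-1}^1|A(z,t)|\dd t\lesssim\langle z\rangle\ve\ell^2 .
\end{equation}

Let $z\in\Gamma_1$. In the window we have $|R|\approx|\rho|\lesssim\ve^{15/16}$. By \eqref{scat} and Lemma \ref{jost}(b),
\[
m\cdot m=\Psi(x,-z)+O(\ve^{15/16})\qquad\text{for }|x|\leq2.
\]
So \eqref{Req} becomes $\partial_tR=8iz^3R-A^*(-z,t)+O(\ve^{5/3})$. Since $\re(8iz^3)\leq1$ on $\Gamma_1$,
\begin{equation}\label{Rsol}
R(z,t)=e^{8iz^3(t+1)}R(z,-1)-\int_{-1}^te^{8iz^3(t-s)}A^*(-z,s)\dd s+O(\ve^{5/3}).
\end{equation}

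\medskip\noindent\textit{Step 4. The radiation emitted in one window.}
Let $\Delta\cE_k$ be the increment of $\cE_k$ across the window. We claim that
\begin{equation}\label{incr}
\Delta\cE_k=\big(\Lambda_k(\zeta)+o(1)\big)\,\ve^2\ell^{\,3-2k/3}.
\end{equation}
Here $\Lambda_k$ is continuous and positive on $\cD$, and $o(1)$ tends to zero with $h$, uniformly in $\zeta$.

Insert \eqref{Rsol} in \eqref{Eeq} and integrate over $|t|\leq1$. By \eqref{old} and \eqref{Aint}, the first term of \eqref{Rsol} contributes $O(\ve^2\ell^4)$. By \eqref{Aest}, the last term contributes $O(\ve^{5/2})$, and so does the replacement of $A$ by $A^*$. Thus
\[
\Delta\cE_k=\frac2\pi\int_{\Gamma_1}(2z)^{2k}\iint_{-1<s<t<1}e^{8iz^3(t-s)}A^*(z,t)A^*(-z,s)\dd s\dd t\dd z+O(\ve^2\ell^4).
\]

The integrand is analytic and rapidly decreasing for $0\leq\im z\leq\frac1{32}$. So we may move the contour to the real line. There $A^*(-\lambda,s)=\overline{A^*(\lambda,s)}$, and the change $\lambda\mapsto-\lambda$ exchanges the roles of $s$ and $t$. Hence
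\begin{equation}\label{fgr}
\Delta\cE_k=\frac1\pi\int_\R(2\lambda)^{2k}|\mathcal A(\lambda)|^2\dd\lambda+O(\ve^2\ell^4),\qquad
\mathcal A(\lambda)=\int_{-1}^1e^{8i\lambda^3t}A^*(\lambda,t)\dd t.
\end{equation}

By \eqref{sq},
\[
\mathcal A(\lambda)=2i\lambda\int_{-1}^1\int g(B^*)\,S\,e^{i(2\lambda x+8\lambda^3t)}\dd x\dd t,\qquad S=(n_2^*)^2-(n_1^*)^2.
\]
On the support of $g(B^*)$ we have $S=1+O(\langle\lambda\rangle^{-1})$. All the $(x,t)$-derivatives of $S$ are bounded there, uniformly in $\lambda$, as one sees by differentiating \eqref{volt}.

Next we rescale the pulse. By \eqref{crest},
\[
B^*(x,t)=1+h-Q_\zeta(x,t)+O(|x|^3+|t|^3),
\]
where $Q_\zeta$ is a positive definite quadratic form that depends continuously on $\zeta$. Define
\[
P(y,\tau)=\ve^{-1}g\big(B^*(\ell y,\ell\tau)\big)\qquad\text{for }|\ell\tau|\leq1,
\]
and extend it by zero. By Lemma \ref{flat}(c), $P-e^{-Q_\zeta}\to0$ locally uniformly as $h\to0$.

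The functions $P$ are also bounded in $\mathcal S(\R^2)$. Indeed, the first derivatives of $B^*(\ell y,\ell\tau)$ are $O(\ell^2|(y,\tau)|)$, and the higher ones are $O(\ell^2)$. So by \eqref{crest} and Lemma \ref{flat}(b), each derivative of $P$ is bounded by a polynomial times $e^{-c(y^2+\tau^2)}$.

With $2\lambda=\ell^{-1/3}r$ we obtain
\[
|\mathcal A(\lambda)|=\ve\,\ell^{5/3}|r|\,\bigg|\iint P(y,\tau)\,S(\ell y,\ell\tau,\lambda)\,e^{i(\ell^{2/3}ry+r^3\tau)}\dd y\dd\tau\bigg|.
\]
The double integral decays rapidly in $r$, uniformly in $h$, by integration by parts in $\tau$. For fixed $r\neq0$ we have $|\lambda|\to\infty$ as $h\to0$, and therefore $S\to1$. Dominated convergence in \eqref{fgr} now proves \eqref{incr}, with
\[
\Lambda_k(\zeta)=\frac1{2\pi}\int_\R r^{2k+2}\bigg|\iint e^{-Q_\zeta(y,\tau)}e^{ir^3\tau}\dd y\dd\tau\bigg|^2\dd r>0.
\]
The error $O(\ve^2\ell^4)$ in \eqref{fgr} is smaller than the main term by at least a factor $\ell$.

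\medskip\noindent\textit{Step 5. End of the continuity argument.}
Let $\zeta^N$, $h_N$, $\ve_N$ and $\ell_N$ be the values at time $t_N-1$. By \eqref{par2} and \eqref{slow} we may use them in \eqref{incr}. Since $E_0$ is conserved and $e_0=2+2h$,
\begin{equation}\label{dh}
h_N-h_{N+1}=\tfrac12\Delta\cE_0=\tfrac12\big(\Lambda_0(\zeta^N)+o(1)\big)\ve_N^2\ell_N^3.
\end{equation}
For small $h_0$ this is positive, so $h_N$ decreases. By \eqref{data} and \eqref{slow}, $h(t)\leq\frac74h_0$. Dividing \eqref{incr} by \eqref{dh}, and recalling that $\ell^{-2}=|\Phi'|$, we get
\begin{equation}\label{dE}
\Delta\cE_k=\Big(\frac{2\Lambda_k(\zeta^N)}{\Lambda_0(\zeta^N)}+o(1)\Big)\int_{h_{N+1}}^{h_N}|\Phi'(y)|^{k/3}\dd y.
\end{equation}

Between windows $G(u)=0$, so there $E_1(u)$ equals the conserved energy. Hence the increment of $e_1(\zeta)$ across a window is $-\Delta\cE_1$. By \eqref{dE},
\begin{equation}\label{e1}
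\sum_N|e_1(\zeta^{N+1})-e_1(\zeta^N)|\lesssim\int_0^{2h_0}|\Phi'|^{1/3}.
\end{equation}
By \eqref{adm}, the right side tends to zero with $h_0$. The values of $\eta$ and $e_1$ determine $\xi$ continuously. So for small $h_0$ the point $\zeta(t)$ stays in the disc with the same center as $\cD$ and half its radius.

We also have $\|u\|_{L^2}^2-8\eta\leq3h_0<\frac1{32}$, and \eqref{slow} prevents $h$ from vanishing in finite time. Together with \eqref{rho1}, this strictly improves all our hypotheses on $[0,T]$. They therefore hold for all $t\geq0$.

\medskip\noindent\textit{Step 6. Asymptotics.}
By \eqref{dh}, the decreasing sequence $h_N$ cannot have a positive limit, so $h(t)\to0$. By \eqref{e1}, $\zeta(t)$ converges to some $\zeta^\infty\in\cD$.

From \eqref{dh} and \eqref{slow},
\[
\ve_{N+1}^{-2}-\ve_N^{-2}\approx\ve_N^{-2}\ell_N^{-2}(h_N-h_{N+1})\approx\ell_N.
\]
Since $\ell_N$ is bounded and non-increasing, $N\ell_N\lesssim\ve_N^{-2}-\ve_0^{-2}\lesssim N$. Lemma \ref{flat}(a) gives $\log\ell_N=o(\Phi(h_N))$. Hence $2\Phi(h_N)\sim\log N$. As $t_N\approx N+1$, this proves \eqref{hlaw}.

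Now let $\int_0^{h_*}|\Phi'|^{k/3}=\infty$. Inside a window $\cE_k$ varies by $O(\ve^{15/8})$, by \eqref{Eeq}, \eqref{rho1} and \eqref{Aest}. Summing \eqref{dE} and using that $e_k(\zeta)$ is bounded, we find
\begin{equation}\label{Ek}
E_k(u(t))\sim\frac{2\Lambda_k(\zeta^\infty)}{\Lambda_0(\zeta^\infty)}\int_{h(t)}^{h_*}|\Phi'(y)|^{k/3}\dd y.
\end{equation}
Finally, (S2), the Gagliardo--Nirenberg inequality and the conservation of mass give
\[
\big|E_k(u)-\|\px^ku\|_{L^2}^2\big|\lesssim1+\|\px^ku\|_{L^2}^{2-1/k}.
\]
So \eqref{Ek} implies \eqref{law}. This completes the proof of Theorem \ref{B}. \qed

\section{Proof of Theorems \ref{A} and \ref{C}}

We first specialize Theorem \ref{B} to $\Phi(h)=h^{-p}+\mathrm{const}$, with $0<p<2$. Then $h(t)\sim(\frac12\log t)^{-1/p}$. Put
\[
\beta(s)=\frac{s(1+p)-3}{6p}.
\]
For integers $k$ with $\beta(k)>0$, formula \eqref{law} says that $\|u(t)\|_{H^k}$ is asymptotic to a positive multiple of $(\log t)^{\beta(k)}$.

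Given a real $s$, choose an integer $k>\max\{s,3\}$, and write $k=\vartheta s+(1-\vartheta)(k+1)$ with $0<\vartheta<1$. Then $\|u\|_{H^k}\leq\|u\|_{H^s}^\vartheta\|u\|_{H^{k+1}}^{1-\vartheta}$. Since $\beta$ is affine, there is $c>0$ such that
\begin{equation}\label{frac}
\|u(t)\|_{H^s}\geq c(\log t)^{\beta(s)}\qquad\text{for large }t.
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
Take $p=1$, so that $\beta(s)=s/3-1/2$. This gives \eqref{rate}, and \eqref{frac} gives the growth for $s>3/2$.

It remains to prove \eqref{half}. Write $E_4=\int\mathcal T\dd x$, and let $\partial_t\mathcal T+\px\mathcal J=0$ be the corresponding local conservation law of mKdV. The monomials in $\mathcal T$ and $\mathcal J$ have at least two factors and involve derivatives of order at most six. Each contains at most one derivative of order six. Suppose that \eqref{half} fails. Then $u(t)$ is bounded in $H^6((0,\infty))$, and hence $\int_0^\infty(|\mathcal T|+|\mathcal J|)\dd x$ is bounded.

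Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[\frac1{50},\infty)$. Since $\dot X\geq\frac1{32}$, for large $t$ we have $\chi(x/t)=1$ on the support of $F$. Therefore
\[
\frac{\mathrm d}{\mathrm dt}\int\big(1-\chi(x/t)\big)\mathcal T\dd x=-\frac1t\int\chi'(x/t)\Big(\mathcal J-\frac xt\mathcal T\Big)\dd x=O(1/t).
\]
It follows that $E_4(u(t))=O(\log t)$. But by \eqref{Ek}, $E_4(u(t))$ grows like $(\log t)^{5/3}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
An admissible function stays admissible if we multiply it by $\delta>0$, or by a cutoff equal to $1$ near the point $1$. This only adds a constant to $\Phi$. So $g$ can be taken compactly supported and as small as we wish.

For (i), choose $p<2$ with $s(1+p)>3$ and apply \eqref{frac}.

For (ii), let $\tau(y)=\inf\{\log t:\ t\geq1,\ 2\log\phi(t)\geq y\}$. The hypothesis on $\phi$ gives $\tau(y)/y\to\infty$. Choose a smooth non-decreasing function $W\geq1$, all of whose derivatives are bounded, such that $W(y)\to\infty$ and $3yW(y)<\tau(y)$ for large $y$. Define $\Phi$ by
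\[
\Phi'(h)=-\frac{W(\log(1/h))}{h}.
\]
Then $\Phi$ is convex and decreasing, and \eqref{adm} holds.

With $y=\log(1/h(t))$ we have $\Phi(h(t))\leq C+yW(y)$. By \eqref{hlaw}, $\log t\leq3yW(y)<\tau(y)$ for large $t$. By the definition of $\tau$, this means that $\phi(t)^2<1/h(t)$. On the other hand, \eqref{law} with $k=6$ and the first condition in \eqref{adm} show that $h(t)\|u(t)\|_{H^6}^2\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For $s>1$ and $M\in\mathbb N$, let $\mathcal U_{s,M}$ be the set of pairs $(g,u_0)\in\mathcal X\times H^\infty$ whose solution satisfies $\|u(t)\|_{H^s}>M$ at some $t>0$. This set is open, by continuous dependence. We show that it is dense.

Functions that vanish near $0$ are dense in $\mathcal X$. So fix $u_0\in H^\infty$ and $g\in\mathcal X$ vanishing near $0$. By Corollary \ref{cor}(i) there is an admissible $g_1\in C_0^\infty$, as small as we wish, with a solution $v$ such that $|v|\leq2$ and $\|v(t)\|_{H^s}\to\infty$. We may take for $v(0)$ the breather $B^0$ of Section \ref{main}. Its Sobolev norms are bounded independently of $g_1$.

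For small $\kappa>0$ put
\[
v_\kappa(x,t)=\kappa v(\kappa x,\kappa^3t),\qquad\widetilde g(y)=g(y)+\kappa^3g_1(y/\kappa).
\]
Since $g=0$ on $[-2\kappa,2\kappa]$, the function $v_\kappa$ solves \eqref{gkdv} with $f(u)=2u^3+\widetilde g(u)$. Moreover $\|v_\kappa(0)\|_{H^j}\lesssim\kappa^{1/2}$ for every $j$. Choosing first $\kappa$ and then $g_1$ small, we make $v_\kappa(0)$ small in $H^\infty$ and $\widetilde g$ close to $g$ in $\mathcal X$. Fix $T>0$ with $\|v_\kappa(T)\|_{H^s}>M$.

Let $u^y$ be the solution of the same equation with data $u_0+v_\kappa(\cdot+y,0)$. By Theorem \ref{wp}, the translates $u^y(\cdot-y,\cdot)$ are bounded in $C^1([0,T]:H^j)$ for every $j$. Their initial values converge weakly to $v_\kappa(0)$ as $y\to\infty$. By local compactness and uniqueness, $u^y(\cdot-y,T)$ converges weakly in $H^s$ to $v_\kappa(T)$. Hence $\|u^y(T)\|_{H^s}>M$ for large $y$. The Sobolev norms of $v_\kappa(\cdot+y,0)$ do not depend on $y$, so $\mathcal U_{s,M}$ is dense.

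The intersection of the sets $\mathcal U_{1+1/j,M}$, over $j,M\in\mathbb N$, is therefore residual in $\mathcal X\times H^\infty$. Both factors are separable Fr\'echet spaces, and the Kuratowski--Ulam theorem concludes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKNS} M. J. Ablowitz, D. J. Kaup, A. C. Newell and H. Segur, \emph{The inverse scattering transform: Fourier analysis for nonlinear problems}, Stud. Appl. Math. 53 (1974).

\bibitem{AM} M. A. Alejo and C. Mu\~noz, \emph{Nonlinear stability of mKdV breathers}, Comm. Math. Phys. 324 (2013).

\bibitem{B96} J. Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE}, Int. Math. Res. Not. (1996), no. 6.

\bibitem{B00} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).

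\bibitem{DT} P. Deift and E. Trubowitz, \emph{Inverse scattering on the line}, Comm. Pure Appl. Math. 32 (1979).

\bibitem{DZ} P. Deift and X. Zhou, \emph{Perturbation theory for infinite-dimensional integrable systems on the line. A case study}, Acta Math. 188 (2002).

\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 1987.

\bibitem{GR} C. Garz\'on and O. Ria\~no, \emph{On Kato's smoothing effects for KdV and Benjamin type equations}, arXiv:2605.30009.

\bibitem{GG} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque 389 (2017).

\bibitem{GL} P. G\'erard and E. Lenzmann, \emph{The Calogero--Moser derivative nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{HRSY} C. Haight, S. Roudenko, D. Son and K. Yang, \emph{Robustness of mKdV breathers: a numerical perspective}, arXiv:2609.27080.

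\bibitem{Hani} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014).

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015).

\bibitem{ILP1} P. Isaza, F. Linares and G. Ponce, \emph{On the propagation of regularity and decay of solutions to the $k$-generalized Korteweg--de Vries equation}, Comm. Partial Differential Equations 40 (2015).

\bibitem{ILP2} P. Isaza, F. Linares and G. Ponce, \emph{On the propagation of regularities in solutions of the Benjamin--Ono equation}, J. Funct. Anal. 270 (2016).

\bibitem{KM} V. I. Karpman and E. M. Maslov, \emph{Perturbation theory for solitons}, Sov. Phys. JETP 46 (1977).

\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Studies in Applied Mathematics, Adv. Math. Suppl. Stud. 8 (1983).

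\bibitem{Kaup} D. J. Kaup, \emph{A perturbation expansion for the Zakharov--Shabat inverse scattering transform}, SIAM J. Appl. Math. 31 (1976).

\bibitem{KLPV} C. E. Kenig, F. Linares, G. Ponce and L. Vega, \emph{On the regularity of solutions to the $k$-generalized Korteweg--de Vries equation}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem{KiM} Yu. S. Kivshar and B. A. Malomed, \emph{Dynamics of solitons in nearly integrable systems}, Rev. Mod. Phys. 61 (1989).

\bibitem{MMR} Y. Martel, F. Merle and P. Rapha\"el, \emph{Blow up for the critical gKdV equation III: exotic regimes}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015).

\bibitem{Mendez} A. J. Mendez, \emph{On the propagation of regularity for solutions of the dispersion generalized Benjamin--Ono equation}, arXiv:1901.00823.

\bibitem{PW} R. L. Pego and M. I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994).

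\bibitem{Poc} O. Pocovnicu, \emph{Explicit formula for the solution of the Szeg\H{o} equation on the real line and applications}, Discrete Contin. Dyn. Syst. 31 (2011).

\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).

\bibitem{St} G. Staffilani, \emph{On the growth of high Sobolev norms of solutions for KdV and Schr\"odinger equations}, Duke Math. J. 86 (1997).

\bibitem{Wad} M. Wadati, \emph{The modified Korteweg--de Vries equation}, J. Phys. Soc. Japan 34 (1973).

\end{thebibliography}
\end{document}
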